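\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\d{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\g{\gamma}
\def\t{\theta}
\def\s{\sigma}
\def\ve{\varepsilon}
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\CI{\mathcal{I}}
\def\CO{\mathcal{O}}
\def\CT{\mathcal{T}}
\def\Kb{\mathbf{K}}
\def\one{\mathbf{1}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\f{\frac}

\begin{document}

\title[Fourier orthogonal series on convex bodies]{Fourier orthogonal series and polynomial projections on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Mean convergence of the Fourier orthogonal series on a convex body in $\RR^d$ is studied. For the Lebesgue measure on a semialgebraic convex body, it is shown that the series converges in $L^p$ for some $p\ne 2$ if and only if the body is a centrally symmetric polytope. Convergence holds for all weight functions bounded above and below. Divergence holds for all weight functions locally bounded below in the interior, and for every sequence of projections onto polynomials. Central symmetry also governs the uniform norm: on a polytope, the smallest norm of a projection onto polynomials of degree $n$ is of exact order $(\log n)^d$ if the polytope is centrally symmetric, and is at least of order $\sqrt n$ otherwise. The positive results rest on a closed formula, in terms of the Chebyshev polynomials, that reproduces polynomials on every centrally symmetric polytope.
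\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a weight function on a compact domain $\Omega$ in $\RR^d$. The $n$-th partial sum $S_n(W;f)$ of the Fourier orthogonal series of $f$ is the orthogonal projection of $f$ onto polynomials of total degree at most $n$. It converges to $f$ in $L^2(\Omega,W)$. The first question outside the Hilbert space theory is whether there is an exponent $p \ne 2$ such that $S_n(W;f)\to f$ in $L^p(\Omega,W)$ for every $f$ in this space.

The answer is known in a few situations that have a great deal of structure:
\begin{enumerate}
\item Interval: the Legendre series converges in $L^p$ for $\f43<p<4$ \cite{Pol}.
\item Cube: for the product Chebyshev weight, $S_n$ is a polyhedral partial sum of a multiple Fourier series, so it converges for $1<p<\infty$.
\item Sphere: the series in spherical harmonics on $\mathbb{S}^d$, $d \ge 2$, converges only for $p=2$ \cite{BC}. This is derived from Fefferman's theorem on the ball multiplier \cite{Fef}, and it extends to eigenfunctions of elliptic operators \cite{KST}.
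\end{enumerate}
Fourier analysis on the ball and the simplex \cite{DX} relies on a second order differential operator and on a closed formula for the reproducing kernels. Xu \cite{X20} found both of them on the cone, and he has recently treated further families in \cite{X26a,X26b}. These tools exist only for special weights on special domains. They are not available for the regular pentagon or hexagon, and we know of no convex body other than a parallelepiped on which mean convergence has been established for some $p \ne 2$.

In this paper we answer the question for all semialgebraic convex bodies, a class that contains the polytopes, the ball and the cone, and for all strictly convex bodies. For $W=1$ the answer is the following (Corollary \ref{cor:main}):
\begin{quote}
\emph{The Fourier orthogonal series converges in $L^p$ for some $p\ne2$ if and only if $\Omega$ is a centrally symmetric polytope.}
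\end{quote}
Thus there is mean convergence on the regular hexagon and octahedron, and there is none on the regular pentagon. The positive part, Theorem \ref{thm:mean}, holds for every weight that is bounded above and below. The negative part, Theorem \ref{thm:div}, holds for every weight that is locally bounded below in the interior, and for arbitrary projections in place of $S_n$.

Our second result concerns the smallest norm $\Lambda_n(\Omega)$ of a projection from $C(\Omega)$ onto polynomials of degree at most $n$. This number is a lower bound for the Lebesgue constant of every orthogonal expansion and every interpolation scheme on $\Omega$. Its order is $n^{(d-1)/2}$ on the ball for $d\ge 2$ \cite{Sun}, and its trigonometric analogue is of order $(\log n)^d$ \cite{SV}. For a polytope we prove, in Theorem \ref{thm:Leb}, that
$$
 \Lambda_n(\Omega)\asymp(\log n)^d \quad\hbox{if $\Omega$ is centrally symmetric},
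 \qquad \Lambda_n(\Omega)\ge c\sqrt n \quad \hbox{otherwise}.
$$

The positive results come from an identity that writes a polynomial on a centrally symmetric polytope as a sum of polynomials on circumscribed parallelepipeds, with no increase in the degree and with control of the norms. It is obtained from Weil's integral formula \cite{Weil}, applied to a level set of the extremal function computed by Lundin \cite{Lun}. The new point is that a circle action forces each term of Weil's formula to preserve the degree. The identity also determines the reproducing kernel of the polytope up to constant factors.

The negative results use ellipses inscribed in $\Omega$, a device introduced for Bernstein inequalities by Sarantopoulos \cite{Sar} and connected with pluripotential theory in \cite{BLMR}. They also use the principle that polynomials of degree $n$ resemble band limited functions at the scale $1/n$, for which see \cite{BO,Gan,Hua,KL}. The form of this principle that we need is proved below.

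The next section collects the background material. The closed formula is established in Section 3 and applied to reproducing kernels and mean convergence in Section 4. Section 5 shows how inscribed ellipses detect central symmetry. Divergence in $L^p$ is proved in Section 6, and the uniform norm is treated in Section 7.

\section{Preliminary}

We fix the notation in the first subsection. The other subsections put results that are essentially known into the form in which they will be used.

\subsection{Fourier orthogonal series and projections}
A convex body $\Omega\subset\RR^d$ is a compact convex set with nonempty interior. Throughout the paper, a \emph{weight} is a function $W\in L^1(\Omega)$ that has a positive lower bound on each compact subset of the interior of $\Omega$. Functions are complex valued, and $\|\cdot\|_{p,W}$ is the norm of $L^p(\Omega,W)$.

Let $\Pi_n$ be the space of polynomials of total degree at most $n$, and let $S_n(W;\cdot)$ be the orthogonal projection of $L^2(\Omega,W)$ onto $\Pi_n$. For $W=1$ its kernel is denoted by $\Kb_n(\Omega;x,y)$. A \emph{projection} onto $\Pi_n$ is a bounded linear operator with range $\Pi_n$ that fixes each element of $\Pi_n$.

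We write $x\cdot y=\sum x_jy_j$, also for complex vectors, $\|x\|$ for the Euclidean norm, and $|k|=\sum|k_j|$ for a multi-index. We let $\TT=\RR/2\pi\mathbb{Z}$, and $T_k(\cos\t)=\cos k\t$ is the Chebyshev polynomial. Positive constants $c$ and $C$ do not depend on $n$.

\subsection{Series on the cube}
The Lebesgue constants of polyhedral partial sums are of order $(\log n)^d$; see \cite{Lif}. We need the case of the simplex,
\begin{equation}\label{eq:Dirichlet}
 \int_{\TT^d}\Big|\sum_{k\in\NN_0^d,\ |k|\le n}e^{\ii k\cdot\t}\Big|\,\d\t\le C(\log n)^d,\qquad n\ge2 .
\end{equation}

\begin{lem}\label{lem:cube}
Let $R$ be a parallelepiped and $2<q<2+\f2d$. The orthogonal projections of $L^2(R)$ onto $\Pi_n$ are uniformly bounded on $L^q(R)$.
\end{lem}

\begin{proof}
We may take $R=[-1,1]^d$. Let $\beta=1-\f q2$, so that $-1<d\beta<0$. The map
$$
f\mapsto f(\cos\t_1,\dots,\cos\t_d)\prod_j(\sin\t_j)^{1/2}
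$$
is an isometry of $L^q(R)$ onto $L^q((0,\pi)^d,\prod_j\sin^\beta\t_j)$. Let $p_k$ be the orthonormal Legendre polynomials. By the transplantation theorem of \cite{AW}, the unitary map that sends $p_k(\cos\t)(\sin\t)^{1/2}$ to the normalized $\cos k\t$ is bounded, together with its inverse, on $L^q((0,\pi),\sin^\beta\t)$ when $-1<\beta<q-1$. We apply it in each variable. It then suffices to bound the multiplier $\one_{|k|\le n}$ on $L^q(\TT^d,\prod_j|\sin\t_j|^\beta)$.

This multiplier is the product of the multipliers $\one_{\ve\cdot k\le n}$, $\ve\in\{\pm1\}^d$. Each of these acts as a modulated Riesz projection on the circles $t\mapsto\t+t\ve$. On such a circle the weight is a geometric mean of $d$ translates of $|\sin t|^{d\beta}$, so its $A_q$ constant is bounded independently of $\t$ by H\"older's inequality. The Riesz projection is bounded on $L^q$ with an $A_q$ weight, with a bound that depends only on $q$ and the $A_q$ constant \cite{HMW}. Fubini's theorem completes the proof.
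\end{proof}

\subsection{Convex sets as multipliers}
For $y\in\RR^d\setminus\{0\}$, let $H_y$ be the Fourier multiplier operator of the half-space $\{\xi:\xi\cdot y<0\}$. Fefferman \cite{Fef} proved that for $d=2$ and $1<p<\infty$, $p\ne2$, there is no constant $C$ such that
\begin{equation}\label{eq:Meyer}
 \Big\|\Big(\sum_j|H_{y_j}f_j|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
\end{equation}
for all finite families $y_j,f_j$. His argument gives the next lemma.

\begin{lem}\label{lem:Fef}
Let $B$ be a convex body with $0$ in its interior, and let $B^*=\{\xi:\xi\cdot y\le1 \hbox{ for all } y\in B\}$. If the set of exposed points of $B$ contains a nonconstant continuous path, then $\one_{B^*}$ is not a multiplier of $L^p(\RR^d)$ for $1<p<\infty$, $p\ne2$.
\end{lem}

\begin{proof}
Suppose that it is a multiplier. For an exposed point $y$ there is $\xi\in\partial B^*$ at which the only supporting hyperplane has normal $y$. Then $\one_{r(B^*-\xi)}$ tends a.e.\ to the symbol of $H_y$ as $r\to\infty$. This multiplier is $\one_{rB^*}$ conjugated by a modulation. Hence the Marcinkiewicz--Zygmund inequality and Fatou's lemma give \eqref{eq:Meyer} in $\RR^d$ for all exposed points $y_j$.

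The inequality persists, with the same constant, if all $y_j$ are replaced by $Ay_j$ for an invertible matrix $A$. By taking a limit, it persists for singular $A$ with $Ay_j\ne0$. Choose $A$ with range $\RR^2\times\{0\}$ such that the directions of $Ay$, along a piece of the path, fill an arc. Testing on tensor products, we obtain \eqref{eq:Meyer} in $\RR^2$ for the directions in this arc. Up to signs, every finite set of directions in the plane is a linear image of a subset of the arc, and $H_{-y}=1-H_y$. This contradicts Fefferman's theorem.
\end{proof}

\subsection{Inscribed ellipses}
An \emph{ellipse} is a map $\g(\t)=v+\re(e^{\ii\t}z)$ with center $v\in\RR^d$ and $z\in\CC^d$; it may degenerate. For an interior point $x$ of $\Omega$, let
$$
 B_x=\{\g'(0):\ \g \hbox{ is an ellipse in $\Omega$ with } \g(0)=x\}.
$$
This is the unit ball of the norm studied in \cite{BLMR}. We need its dual description.

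A \emph{partition} is a finite family $\ell=(\ell_0,\dots,\ell_k)$ of nonzero affine functions that are nonnegative on $\Omega$ and satisfy $\sum\ell_j=1$. We associate with it a quadratic form and a possibly degenerate ellipsoid,
$$
 \Phi_\ell(x,y)=\sum_j\f{(\partial_y\ell_j)^2}{\ell_j(x)},\qquad
 E_\ell(x)=\Big\{\sum_j\f{a_j\nabla\ell_j}{\sqrt{\ell_j(x)}}:\ a\in\RR^{k+1},\ \|a\|\le1\Big\}.
$$
The support function of $E_\ell(x)$ is $\Phi_\ell(x,\cdot)^{1/2}$. An affine function $L$ that maps $\Omega$ onto $[-1,1]$ will be called a \emph{slab}. It gives the partition $\f12(1\pm L)$, whose form is $(\partial_yL)^2/(1-L(x)^2)$.

\begin{lem}\label{lem:dual}
The maximum $\Phi(x,y)=\max_\ell\Phi_\ell(x,y)$ is attained, and it is continuous in $(x,y)$. Moreover, $B_x=\{y:\Phi(x,y)\le1\}$, so that $B_x^*$ is the closed convex hull of the sets $E_\ell(x)$.
\end{lem}

\begin{proof}
The ellipse with $\g(0)=x$, $\g'(0)=y$ and $\g(\pi)=x'$ satisfies, for affine $\lambda$,
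\begin{equation}\label{eq:half}
 \lambda(\g(\t))=\lambda(x)\cos^2\tfrac\t2+2\,\partial_y\lambda\,\sin\tfrac\t2\cos\tfrac\t2+\lambda(x')\sin^2\tfrac\t2 .
\end{equation}
Hence it lies in $\Omega$ if and only if
\begin{equation}\label{eq:disc}
 (\partial_y\lambda)^2\le\lambda(x)\lambda(x')\quad\hbox{for every affine $\lambda$ with $\lambda\ge0$ on $\Omega$}.
\end{equation}
In that case $\Phi_\ell(x,y)\le\sum\ell_j(x')=1$ for every partition.

Partitions are exactly the families $\ell_j(u)=t_j(1-\eta_j\cdot(u-x))$ with $\eta_j\in(\Omega-x)^*$, $t_j>0$, $\sum t_j=1$ and $\sum t_j\eta_j=0$. For these, $\Phi_\ell(x,y)=\sum t_j(\eta_j\cdot y)^2$. By Carath\'eodory's theorem the maximum is attained, and it is the value at $0$ of the least concave majorant of $(\eta\cdot y)^2$ on $(\Omega-x)^*$. If this value is at most $1$, a supporting hyperplane at the interior point $0$ gives $v$ with $(\eta\cdot y)^2\le1-\eta\cdot v$ on $(\Omega-x)^*$. This is \eqref{eq:disc} with $x'=x+v$. Finally, $\Phi$ is finite and convex in $(x,y)$, hence continuous.
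\end{proof}

\section{A closed formula on centrally symmetric polytopes}

In this section and the next one, $\Omega$ is a centrally symmetric polytope. After a translation,
$$
 \Omega=\{x\in\RR^d:|\eta_j\cdot x|\le1,\ 1\le j\le m\},
$$
where the vectors $\eta_j$ span $\RR^d$ and no two of them are proportional. Let $\CI$ be the family of sets $I\subset\{1,\dots,m\}$ for which $(\eta_j)_{j\in I}$ is a basis, and let $M=\#\CI$. Each $I\in\CI$ defines a parallelepiped
$$
 R_I=\{x:|\eta_j\cdot x|\le1,\ j\in I\}\supset\Omega .
$$
For $\t=(\t_j)_{j\in I}\in\TT^d$, let $z_I(\t)\in\CC^d$ be the solution of $\eta_j\cdot z=e^{\ii\t_j}$, $j\in I$, and define
$$
 \s_I=\{\t\in\TT^d:\ |\eta_j\cdot z_I(\t)|\le1,\ 1\le j\le m\}.
$$
If $\t\in\s_I$, then $\re z_I(\t)\in\Omega$. Adding the same number $t$ to all $\t_j$ multiplies $z_I(\t)$ by $e^{\ii t}$, so it preserves $\s_I$.

Let $\kappa_0=1$ and $\kappa_l=2$ for $l\ge1$. For $k=(k_j)_{j\in I}\in\NN_0^d$ and $f\in C(\Omega)$, set
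$$
 T_k^I(x)=\prod_{j\in I}\kappa_{k_j}T_{k_j}(\eta_j\cdot x),\qquad
 a_k^I(f)=\f1{(2\pi)^d}\int_{\s_I}f\big(\re z_I(\t)\big)e^{-\ii k\cdot\t}\,\d\t,
$$
and
$$
 Q_n^If=\sum_{|k|\le n}a_k^I(f)\,T_k^I\in\Pi_n .
$$

\begin{thm}\label{thm:formula}
If $f\in\Pi_n$, then $a_k^I(f)=0$ for all $I \in \CI$ and $|k|>n$, and
\begin{equation}\label{eq:formula}
 f=\sum_{I\in\CI}Q_n^If .
\end{equation}
\end{thm}

\begin{proof}
Write $f(\f12(z+\bar z))=\sum_{|l|\le n}F_l(z)$, where $F_l$ collects the monomials $z^\alpha\bar z^\beta$ with $|\alpha|-|\beta|=l$. By the invariance of $\s_I$,
\begin{equation}\label{eq:circle}
 \int_{\s_I}F_l(z_I(\t))e^{-\ii k\cdot\t}\,\d\t=0\qquad\hbox{unless } l=|k| .
\end{equation}
This proves the first assertion.

Next we derive a smooth form of Weil's formula, using the calculus of \cite{And}. Every complex number can be written as $\cosh(\tau+\ii\t)$ with a unique $\tau\ge0$. Let $h$ be smooth and nonincreasing, with $h=1$ on $[0,1]$ and $h=0$ on $[1+\ve,\infty)$, and define $\chi(\cosh(\tau+\ii\t))=h(\tau)$. Then $\chi\in C_c^\infty(\CC)$, and $\chi=1$ near $[-1,1]$. Fix $x\in\Omega$. For $\zeta\in\CC^d$ let $\chi_j=\chi(\eta_j\cdot\zeta)$, and consider the forms
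$$
 \alpha_j=\f{\d(\eta_j\cdot\zeta)}{\eta_j\cdot(\zeta-x)},\qquad \omega_j=\chi_j+\bar\partial\chi_j\wedge\alpha_j .
$$
The forms $\omega_j$ and $(1-\chi_j)\alpha_j$ are smooth. Let $D=\bar\partial+\iota$, where $\iota$ is the contraction with the vector field $\sum_l(\zeta_l-x_l)\partial/\partial\zeta_l$. Then $D$ is an antiderivation, and $\iota\alpha_j=1$ gives
$$
 Df=0,\qquad D\omega_j=0,\qquad 1-\omega_j=D\big((1-\chi_j)\alpha_j\big).
$$
The integral of a form over $\CC^d$ will mean the integral of its part of degree $2d$. By Stokes' theorem, $\int D\beta=0$ for every smooth form $\beta$ with compact support.

Fix $I_0\in\CI$. Since $\bigwedge_{j\in I_0}\omega_j$ has compact support, the factors $\omega_j$ with $j\notin I_0$ can be replaced by $1$, one at a time, in the integral below. The Cauchy--Pompeiu formula in each of the variables $\eta_j\cdot\zeta$, $j\in I_0$, then gives
$$
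 \int f\,\omega_1\wedge\dots\wedge\omega_m=\int f\bigwedge_{j\in I_0}\omega_j=(-2\pi\ii)^df(x).
$$
We expand the left-hand side. Sets of linearly dependent $\eta_j$ contribute nothing, so
\begin{equation}\label{eq:Weil}
 (-2\pi\ii)^df(x)=\sum_{I\in\CI}\int f\prod_{j\notin I}\chi_j\bigwedge_{j\in I}(\bar\partial\chi_j\wedge\alpha_j).
\end{equation}

In the term with index $I$, use the coordinates $\eta_j\cdot\zeta=\cosh(\tau_j+\ii\t_j)$, $j\in I$. The generating function $\sinh u/(\cosh u-s)=\sum_{l\ge0}\kappa_lT_l(s)e^{-lu}$ shows that
$$
 \bar\partial\chi_j\wedge\alpha_j=\ii h'(\tau_j)\sum_{l\ge0}\kappa_lT_l(\eta_j\cdot x)e^{-l(\tau_j+\ii\t_j)}\,\d\tau_j\wedge\d\t_j .
$$
As $\ve\to0$, the probability measure $-h'(\tau)\d\tau$ concentrates at $\tau=1$. The point with all $\tau_j=1$ is
$$
 \zeta_I(\t)=\tfrac12\big(e\,z_I(\t)+e^{-1}\overline{z_I(\t)}\big)=\cosh(1)\re z_I(\t)+\ii\sinh(1)\im z_I(\t).
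$$
For $j\notin I$, the number $\eta_j\cdot\zeta_I(\t)$ therefore lies inside the curve $\tau=1$ if $|\eta_j\cdot z_I(\t)|<1$, and outside it if $|\eta_j\cdot z_I(\t)|>1$. Equality holds only on a null set: $|\eta_j\cdot z_I(\t)|^2$ is a nonconstant trigonometric polynomial, because $\eta_j$ has at least two nonzero coordinates in the basis $I$. Thus $\prod_{j\notin I}\chi_j\to\one_{\s_I}(\t)$ for a.e.\ $\t$, and dominated convergence in \eqref{eq:Weil} gives
$$
 f(x)=\sum_{I\in\CI}\sum_{k\in\NN_0^d}T_k^I(x)\,\f{e^{-|k|}}{(2\pi)^d}\int_{\s_I}f(\zeta_I(\t))e^{-\ii k\cdot\t}\,\d\t .
$$
Finally, $f(\zeta_I(\t))=\sum_le^lF_l(z_I(\t))$. By \eqref{eq:circle}, the coefficient of $T_k^I(x)$ is $a_k^I(f)$.
\end{proof}

\begin{rem}
For the cube, \eqref{eq:formula} is the Chebyshev expansion. For the regular hexagon we can take $\eta_1+\eta_2+\eta_3=0$. There are then three terms, and each $\s_I$ is the band $\cos(\t_1-\t_2)\le-\f12$, which occupies one third of $\TT^2$.
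\end{rem}

A polynomial of norm one on $\Omega$ can be exponentially large on $R_I$. This does not happen to its component $Q_n^If$.

\begin{prop}\label{prop:L2}
For $f\in\Pi_n$ and $I\in\CI$,
$$
 \int_{R_I}|Q_n^If|^2\,\d x\le2^d\int_\Omega|f|^2\,\d x .
$$
\end{prop}

\begin{proof}
For $G\in L^2(\TT)$ let $UG=\sum_{l\ge0}\kappa_l\widehat G(l)T_l$, a series that converges in $L^2(-1,1)$. Write the even and odd parts of $G$ on $(0,\pi)$ as $g_+(\cos\t)$ and $g_-(\cos\t)$. The operator $U$ sends $\cos l\t$ to $T_l$, and it sends $\sin l\t$ to $-\ii T_l$ for $l \ge 1$. The finite Hilbert transform
$$
 Hg(s)=\f1\pi\,\mathrm{p.v.}\!\int_{-1}^1\f{g(t)}{s-t}\,\d t
$$
sends $\sin(l\arccos t)$ to $T_l$, and it is a contraction of $L^2(-1,1)$. Hence $UG=g_+-\ii Hg_-$, and
$$
 \int_{-1}^1|UG|^2\,\d s\le2\int_{-1}^1\big(|g_+|^2+|g_-|^2\big)\d s=\int_\TT|G(\t)|^2|\sin\t|\,\d\t .
$$
Apply $U$ in each variable to the function equal to $f(\re z_I(\t))$ on $\s_I$ and to $0$ elsewhere. Since $a_k^I(f)=0$ for $|k|>n$, the result is $Q_n^If$ in the coordinates $s_j=\eta_j\cdot x$, $j\in I$. In these coordinates $\re z_I(\t)=(\cos\t_j)_{j\in I}$. This map is $2^d$-to-one, has Jacobian $\prod|\sin\t_j|$, and sends $\s_I$ into $\Omega$. The inequality follows.
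\end{proof}

\section{Reproducing kernels and mean convergence}

Let $W$ be bounded above and below on the centrally symmetric polytope $\Omega$. We normalize it so that $0<w_0\le W\le1$. Let $S_n^I$ be the orthogonal projection of $L^2(R_I)$ onto $\Pi_n$, whose kernel is an explicit sum of products of Legendre polynomials. Extending $Wf$ by zero outside $\Omega$, we define
$$
 A_nf=\f1M\sum_{I\in\CI}S_n^I(Wf)\big|_\Omega .
$$

\begin{thm}\label{thm:kernel}
The operator $A_n$ is self-adjoint on $L^2(\Omega,W)$, its range lies in $\Pi_n$, and
\begin{equation}\label{eq:frame}
 \f{w_0}{2^dM^2}\,S_n(W;\cdot)\le A_n\le S_n(W;\cdot).
\end{equation}
In particular, in the order of positive semidefinite kernels,
$$
 \f1M\sum_{I\in\CI}\Kb_n(R_I;\cdot,\cdot)\le\Kb_n(\Omega;\cdot,\cdot)\le2^dM\sum_{I\in\CI}\Kb_n(R_I;\cdot,\cdot).
$$
\end{thm}

\begin{proof}
We have
$$
\langle A_nf,g\rangle_W=\f1M\sum_I\big\langle S_n^I(Wf),S_n^I(Wg)\big\rangle_{L^2(R_I)}.
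$$
Hence $A_n$ is self-adjoint, $0\le A_n\le1$, and $A_n$ vanishes on the orthogonal complement of $\Pi_n$. For $f\in\Pi_n$, Theorem \ref{thm:formula} gives
$$
 \|f\|_{2,W}^2=\sum_I\langle Wf,Q_n^If\rangle_{L^2(R_I)}=\sum_I\langle S_n^I(Wf),Q_n^If\rangle_{L^2(R_I)} .
$$
By the Cauchy--Schwarz inequality and Proposition \ref{prop:L2},
$$
 \|f\|_{2,W}^4\le M\langle A_nf,f\rangle_W\cdot2^dMw_0^{-1}\|f\|_{2,W}^2 .
$$
This proves \eqref{eq:frame}. The statement on the kernels is the case $W=1$.
\end{proof}

We can now prove mean convergence. The last step, which combines a Neumann series with interpolation, is a standard device; see \cite{DR} for its use with orthogonal polynomials on the circle.

\begin{thm}\label{thm:mean}
Let $\Omega$ be a centrally symmetric polytope in $\RR^d$, and let $0<w_0\le W\le1$. There is $\ve>0$, depending only on $\Omega$ and $w_0$, such that for $|p-2|<\ve$ and $f\in L^p(\Omega,W)$,
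$$
 \sup_n\|S_n(W;f)\|_{p,W}\le C\|f\|_{p,W}\qquad\hbox{and}\qquad \lim_{n\to\infty}\|S_n(W;f)-f\|_{p,W}=0 .
$$
\end{thm}

\begin{proof}
Let $\mu=w_0/(2^dM^2)$. By \eqref{eq:frame} and the spectral theorem,
$$
 S_n(W;\cdot)=\sum_{j=0}^\infty A_n(1-A_n)^j,
$$
and the $j$-th term has norm at most $(1-\mu)^j$ on $L^2(\Omega,W)$. Let $q=2+\f1d$. By Lemma \ref{lem:cube}, the norm of $A_n$ on $L^q(\Omega,W)$ is at most some $C_0=C_0(\Omega,w_0)$, so the $j$-th term has norm at most $(1+C_0)^{j+1}$ there. For $\f1p=\f{1-s}2+\f sq$, the Riesz--Thorin theorem bounds its norm on $L^p(\Omega,W)$ by
$$
 (1+C_0)^s\big[(1-\mu)^{1-s}(1+C_0)^s\big]^j .
$$
For small $s>0$ these bounds are summable, and they do not depend on $n$. Duality gives the same conclusion for $p<2$. Convergence follows from the density of polynomials.
\end{proof}

\section{Inscribed ellipses and central symmetry}

We return to a general convex body. Our aim is to show that, apart from centrally symmetric polytopes, the sets $B_x$ satisfy the hypothesis of Lemma \ref{lem:Fef}. We first examine their faces.

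\begin{lem}\label{lem:faces}
Let $x$ be an interior point of $\Omega$, and let $d \ge 2$.
\begin{enumerate}
\item If $\Omega$ is strictly convex, then so is $B_x$.
\item For each facet $F$ of $B_x$ there is a slab $L$ such that $\nabla L$ is normal to a facet of $\Omega-\Omega$, and $(\partial_yL)^2=1-L(x)^2$ for all $y\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be a convex subset of $\partial B_x$, and let $\ell$ attain the maximum $\Phi(x,y_0)=1$ at a relative interior point $y_0$ of $F$. The convex function $\Phi_\ell(x,\cdot)$ is at most $1$ on $F$, so it equals $1$ on $F$. Since it is a sum of squares, each $\partial_y\ell_j$ is constant for $y\in F$.

For $y\in F$ choose an ellipse $\g_y$ in $\Omega$ with $\g_y(0)=x$ and $\g_y'(0)=y$. Because $\Phi_\ell(x,y)=1$, equality holds in \eqref{eq:disc} for each $\ell_j$. By \eqref{eq:half}, $\ell_j\circ\g_y$ does not depend on $y$, and it vanishes at some $\t_j\in(0,2\pi)$. Since $\sum\ell_j=1$, the $\t_j$ are not all equal; say $\t_0\ne\t_1$. A trigonometric polynomial of degree one is determined linearly by its values at $0,\t_0,\t_1$. Consequently, for some real numbers $\beta,\beta_0,\beta_1$,
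\begin{equation}\label{eq:face}
 F\subset\beta x+\beta_0F_0+\beta_1F_1,\qquad F_j=\Omega\cap\{\ell_j=0\}.
\end{equation}
If $\Omega$ is strictly convex, then $F_0$ and $F_1$ are points. This proves (1).

If $F$ is a facet, all $\nabla\ell_j$ are normal to $F$. Each $\ell_j$ vanishes somewhere on $\Omega$, so it is a positive multiple of $1+L$ or $1-L$ for a single slab $L$. Merging proportional terms does not change $\Phi_\ell$, whence $(\partial_yL)^2=1-L(x)^2$ on $F$. Let $F_\pm=\Omega\cap\{L=\pm1\}$. By \eqref{eq:face}, the set $F_+-F_-$ has dimension $d-1$, and it is the face of $\Omega-\Omega$ with normal $\nabla L$.
\end{proof}

For an orthonormal pair $(b,a)$ in $\RR^{k+1}$ we write
$$
 b(\t)=b\cos\tfrac\t2+a\sin\tfrac\t2,
$$
and $b(\t)^2$ denotes the vector of the squares of its coordinates. The map $\t\mapsto b(\t)^2$ is an ellipse that touches every facet of the standard $k$-simplex. The next lemma lifts an open family of such ellipses to any polytope without a center of symmetry. Circumscribed simplices and strips were used in a similar spirit by Ma'u to compute the extremal function of a polytope.

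\begin{lem}\label{lem:simplex}
Let $\Omega$ be a polytope that is not centrally symmetric. There exist a partition $\ell=(\ell_0,\dots,\ell_k)$ with $k\ge2$, a nonempty open set $\CO$ of orthonormal pairs in $\RR^{k+1}$, an ellipse $g$ in $\RR^d$ and a linear map $J:\RR^{k+1}\to\RR^d$ with the following property. For every $(b,a)\in\CO$, the ellipse
$$
 \g_{b,a}(\t)=g(\t)+J\big(b(\t)^2\big)
$$
lies in $\Omega$, starts at an interior point, and satisfies $\ell(\g_{b,a}(\t))=b(\t)^2$.
\end{lem}

\begin{proof}
Write $\Omega=\bigcap_j\{\lambda_j\ge0\}$, with one affine function for each facet, and let $\CT$ be the polytope $\{t\ge0:\sum t_j\lambda_j=1\}$. For $z\in\CC^d$ put
$$
 N_t(z)=\sum_jt_j|\nabla\lambda_j\cdot z|,\qquad N(z)=\max_{t\in\CT}N_t(z).
$$
The ellipse $v+\re(e^{\ii\t}z)$ lies in $\Omega$ if and only if $\lambda_j(v)\ge|\nabla\lambda_j\cdot z|$ for all $j$. By Farkas' lemma, a system $\lambda_j(v)\ge r_j$ is solvable if and only if $\sum t_jr_j\le1$ on $\CT$. Thus a center $v$ for $z$ exists if and only if $N(z)\le1$.

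At a vertex $t$ of $\CT$, the functions $\lambda_j$ with $t_j>0$ are linearly independent, so their gradients satisfy exactly one linear relation up to a factor. If there are two of them, they come from a slab $L$, and $N_t(z)=|\nabla L\cdot z|$. Let $\mathcal L$ be the finite set of these slabs, and let $N_0(z)=\max_{L\in\mathcal L}|\nabla L\cdot z|$, with $N_0=0$ if $\mathcal L$ is empty. At every other vertex there are at least three gradients, and no two of them are proportional.

\emph{Step 1: $N\ne N_0$.} Suppose that $N=N_0$. Then
$$
K:=\tfrac12(\Omega-\Omega)=\{u\in\RR^d:N_0(u)\le1\}.
$$
Let $N_0(z)\le1$, and call $L\in\mathcal L$ active if $|\nabla L\cdot z|=1$. Every center $v$ for $z$ satisfies $L(v)=0$ for all active $L$. If the active gradients span $\RR^d$, the center $v(z)$ is therefore unique, and it belongs to a fixed finite set. This applies to the vertices of $K$.

Let $[u_0,u_1]$ be an edge of $K$ and let $u=u_1-u_0$. The set
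$$
Z=\{\zeta\in\CC:N_0(u_0+\zeta u)\le1\}
$$
is compact and convex, so $\partial Z$ is connected, and it contains $0$ and $1$. For $\zeta\in\partial Z$, the slabs that are active along the edge remain active at $u_0+\zeta u$, and their gradients span $u^\perp$. Some slab with $\nabla L\cdot u\ne0$ is active as well. Thus $v(u_0+\zeta u)$ is defined on $\partial Z$. It has a closed graph and a finite range, so it is constant, and $v(u_0)=v(u_1)$.

The edge graph of $K$ is connected, so all vertices have the same center $v$, and $v+K\subset\Omega$. These two bodies have the same width in every direction, hence they coincide. This contradicts the hypothesis on $\Omega$.

\emph{Step 2: a unique maximizer.} The functions $N_t$ are real analytic on the connected open set where all $\nabla\lambda_j\cdot z\ne0$. Choose $z$ in this set with $N(z)=1>N_0(z)$, and such that $N_t(z)\ne N_{t'}(z)$ for all vertices $t,t'$ with $N_t\not\equiv N_{t'}$. Let $t$ be a vertex with $N_t(z)=1$. It has $k+1\ge3$ nonzero entries.

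Suppose that another vertex $t'$ satisfies $N_{t'}(z)=1$, so that $N_{t'}\equiv N_t$. The functions $z \mapsto |\eta\cdot z|$, for pairwise non-proportional $\eta$, are linearly independent, since they are singular on different hyperplanes. Hence there is a bijection $j\mapsto j'$ between the supports with $t'_{j'}\nabla\lambda_{j'}=\pm t_j\nabla\lambda_j$. The linear relation is unique, so all signs agree. They are negative, since $t'\ne t$. Each $t_j\lambda_j+t'_{j'}\lambda_{j'}$ is then a positive constant, and $\f12(t+t')$ is a convex combination of vertices that come from slabs. This gives $N_t\le N_0$, a contradiction.

\emph{Step 3: the family.} Let $\ell_0,\dots,\ell_k$ be the nonzero functions $t_j\lambda_j$. By Step 2 and Farkas' lemma, for small $\ve>0$ there is a center $v$ for $z$ such that $\lambda_j(v)\ge|\nabla\lambda_j\cdot z|+\ve$ whenever $t_j=0$. The ellipse $\g(\t)=v+\re(e^{\ii\t}z)$ stays away from these facets.

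Since $\sum\ell_j(v)=1=\sum|\nabla\ell_j\cdot z|$, we have $\ell_j(v)=|\nabla\ell_j\cdot z|>0$ for each $j$. Hence $\ell_j(\g(\t))$ is the square of a nonzero linear form in $\cos\f\t2$ and $\sin\f\t2$. We can thus write $\ell(\g(\t))=b_*(\t)^2$ for a pair $(b_*,a_*)$, which is orthonormal because $\sum\ell_j=1$. The ellipse meets $\partial\Omega$ for finitely many $\t$ only, so after shifting $\t$ we may assume that $\g(0)$ is interior.

The linear part of $\ell$ maps $\RR^d$ onto the hyperplane $\sum s_j=0$. Let $J$ be a linear map that is a right inverse on this hyperplane, and set $g(\t)=\g(\t)-J(b_*(\t)^2)$. Then $\ell(\g_{b,a}(\t))=b(\t)^2\ge0$ for every orthonormal pair. For $(b,a)$ near $(b_*,a_*)$, the remaining $\lambda_j$ stay positive on $\g_{b,a}$, and $\g_{b,a}(0)$ stays in the interior.
\end{proof}

\begin{thm}\label{thm:geom}
Let $\Omega$ be a convex body that is semialgebraic or strictly convex, and is not a centrally symmetric polytope. Then, for all $x$ in a nonempty open subset of $\Omega$, the exposed points of $B_x$ contain a nonconstant continuous path.
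\end{thm}

\begin{proof}
Necessarily $d\ge2$. If $\Omega$ is strictly convex, every boundary point of $B_x$ is exposed, by Lemma \ref{lem:faces}.

Let $\Omega$ be semialgebraic. We use two standard facts \cite[Chapter 2]{BCR}: a set defined from semialgebraic sets by a first order formula is semialgebraic, and an infinite semialgebraic set contains a nonconstant path. The set of exposed points of $B_x$ is semialgebraic. By Straszewicz's theorem it is infinite unless $B_x$ is a polytope. It therefore suffices to rule out that $B_x$ is a polytope for a dense set of $x$.

Suppose that this happens. The unit normals of the facets of $\Omega-\Omega$ form a countable semialgebraic set, hence a finite one. Let $L_1,\dots,L_s$ be the corresponding slabs. By Lemma \ref{lem:faces},
\begin{equation}\label{eq:slabs}
 \Phi(x,y)=\max_{1\le j\le s}\f{(\partial_yL_j)^2}{1-L_j(x)^2}
\end{equation}
for a dense set of $x$, and by continuity for all interior $x$. In particular, every $B_x$ is a polytope. Each $x_0\in\partial\Omega$ satisfies $L(x_0)=1$ for some slab $L$, so $\Phi(x,\nabla L)\to\infty$ as $x\to x_0$. By \eqref{eq:slabs}, $|L_j(x_0)|=1$ for some $j$. Hence $\Omega=\bigcap_j\{|L_j|\le1\}$ is a polytope, and Lemma \ref{lem:simplex} applies.

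Fix $b$ and let $a$ vary with $(b,a)\in\CO$. There are infinitely many such $a$, since $k\ge2$. The point $x=\g_{b,a}(0)$ does not depend on $a$, and $b_j^2=\ell_j(x)>0$. The linear map $y\mapsto(\partial_y\ell_j/b_j)_j$ sends $B_x$ into the unit ball by Lemma \ref{lem:dual}, and it sends $\g_{b,a}'(0)\in B_x$ to the unit vector $a$. So the image of the polytope $B_x$ has infinitely many extreme points, which is impossible.
\end{proof}

\section{Divergence of Fourier orthogonal series on convex bodies}

In this section we turn a projection onto $\Pi_n$ into a Fourier multiplier that is close to the indicator function of $B_x^*$. This replaces the transplantation argument of \cite{KST}, which requires a differential operator. We assume, without loss of generality, that $\Omega$ has diameter at most $1$, and we fix an interior point $x$.

For a partition $\ell=(\ell_0,\dots,\ell_k)$ and $w\in\CC^{k+1}$, define
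\begin{equation}\label{eq:beam}
 G_N^w(u)=\sum_{\ve\in\{\pm1\}^{k+1}}\Big(\sum_{j=0}^k\ve_jw_j\sqrt{\ell_j(u)}\Big)^{2N},\qquad u\in\Omega .
\end{equation}
Only even powers of the square roots survive the summation, so $G_N^w\in\Pi_N$.

\begin{lem}\label{lem:beam}
Let $\xi\in E_\ell(x)$, $N\ge1$, $0<\delta<1$ and $0\le\nu\le(1-\delta)N$. There is $q\in\Pi_N$ such that, for $u\in\Omega$,
$$
 |q(u)|\le C,\qquad \big|q(u)-e^{\ii\nu\xi\cdot(u-x)}\big|\le C\big(N\|u-x\|^2+e^{-c\delta N}\big),
$$
where the constants depend only on $\ell$ and $x$.
\end{lem}

\begin{proof}
Let $s(u)$ be the unit vector $(\sqrt{\ell_j(u)})_j$, let $b=s(x)$, and write $\xi=\sum a_j\nabla\ell_j/b_j$ with $\|a\|\le1$. Since $\sum\nabla\ell_j=0$, we may assume that $a\cdot b=0$. Take $w=b+\ii\f\nu Na$ and $q=\f12G_N^w$. For every real unit vector $s$,
\begin{equation}\label{eq:modulus}
 |w\cdot s|^2\le1-\delta\big(1-(b\cdot s)^2\big).
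\end{equation}
Hence $|q|\le2^k$, and it suffices to prove the second estimate for $u$ in a fixed small neighborhood of $x$. If the signs $\ve_j$ are not all equal, then $|\sum\ve_jb_js_j(u)|\le1-c$ there, so the corresponding term is $O(e^{-c\delta N})$ by \eqref{eq:modulus}. The two remaining terms contribute $(w\cdot s(u))^{2N}$ to $q$. Taylor's formula gives
$$
 w\cdot s(u)=e^{\ii\nu\xi\cdot(u-x)/(2N)}+O(\|u-x\|^2).
$$
It remains to use $|\alpha^{2N}-\beta^{2N}|\le2N|\alpha-\beta|$ for $|\alpha|,|\beta|\le1$.
\end{proof}

Let $X$ be either $L^p(\Omega,W)$ with $1<p<\infty$, or $C(\Omega)$, in which case we set $p=\infty$. For $p<\infty$ we assume that
\begin{equation}\label{eq:max}
 \sup_{t>0}\,t^{-d}\int_{\Omega\cap\{\|u-x\|\le t\}}W(u)\,\d u<\infty,
\end{equation}
which holds for a.e.\ $x$. For large $n$, let $r$ be the smallest odd integer with $r\ge n^{3/4}$. Define
$$
 \varphi(u)=\Big(\f{T_r(\|u-x\|)}{r\|u-x\|}\Big)^{2d+2},\qquad e_\xi(u)=e^{\ii n\xi\cdot(u-x)} .
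$$
Then $\varphi$ is a polynomial of degree at most $(2d+2)r$. It satisfies $0\le\varphi(u)\le C(1+r\|u-x\|)^{-2d-2}$ on $\Omega$, and $\varphi(u)\ge c$ for $r\|u-x\|\le\f12$.

Fix a smooth nonzero $\rho_0\ge0$ supported in the ball of radius $\f12$. Let $\rho(u)=c_nr^d\rho_0(r(u-x))$, with $c_n\asymp1$ chosen so that $\int\rho\varphi=1$. Summing over dyadic annuli and using \eqref{eq:max}, we obtain the first of the estimates
\begin{equation}\label{eq:norms}
 \big\|(1+r\|\cdot-x\|)^{-2d}\big\|_X\le Cr^{-d/p},\qquad \int\rho\,|f|\,\d u\le Cr^{d/p}\|f\|_X .
\end{equation}
The second one is H\"older's inequality. For a projection $P$ of $X$ onto $\Pi_n$, we define
$$
 m_P(\xi)=\int\rho(u)\,\overline{e_\xi(u)}\,P(\varphi e_\xi)(u)\,\d u,\qquad\xi\in\RR^d .
$$

\begin{prop}\label{prop:transfer}
The following statements hold for all large $n$.
\begin{enumerate}
\item Let $E$ be the convex hull of $0$ and finitely many fixed points of $\bigcup_\ell E_\ell(x)$. Then $|m_P(\xi)-1|\le Cn^{-1/2}\|P\|$ for $\xi\in(1-n^{-1/8})E$.
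\item Let $n^{-1/8}\le\delta\le1$. If $\xi$ lies in a fixed bounded set and $\xi\cdot y\ge1+\delta$ for some $y\in B_x$, then $|m_P(\xi)|\le Cn^{-1/16}\|P\|$. The constant may depend on $\delta$ if $p<\infty$, but not if $p=\infty$.
\item If $p<\infty$, then $m_P$ is a multiplier of $L^p(\RR^d)$ of norm at most $C\|P\|$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\xi_1,\dots,\xi_s$ be the given points and $\delta=n^{-1/8}$. Write $\xi=\sum t_j\xi_j$ with $t_j\ge0$ and $\sum t_j\le1-\delta$. Apply Lemma \ref{lem:beam} to $\xi_j$ with $\nu=nt_j$, $N=\lceil nt_j+\delta n/(3s)\rceil$, and $\delta/(3s)$ in place of $\delta$. The product $q$ of the resulting polynomials has degree at most $n-\f23\delta n+s$, so $\varphi q\in\Pi_n$ for large $n$. Moreover,
$$
 |\varphi(q-e_\xi)|\le C\varphi\cdot\big(n\|u-x\|^2+e^{-cn^{3/4}}\big)\le Cn^{-1/2}(1+r\|u-x\|)^{-2d}.
$$
Since $P(\varphi e_\xi)-\varphi e_\xi=(P-1)(\varphi e_\xi-\varphi q)$, the assertion follows from \eqref{eq:norms}.

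(2) Let $\g$ be an ellipse in $\Omega$ with $\g(0)=x$ and $\g'(0)=y$. Put $\lambda=1-\f\delta4$ and $\Gamma(\t)=\lambda(\g(\t)-x)$, and note that $\lambda\,\xi\cdot y\ge1+\f\delta2$. Fix a closed ball $B$ about $x$ in the interior of $\Omega$. Since $r\delta\to\infty$, all points $u+\Gamma(\t)$ with $u\in\operatorname{supp}\rho$ lie in $\lambda\Omega+(1-\lambda)B$. This is a compact subset of the interior that depends only on $\delta$.

Let $V$ be the de la Vall\'ee Poussin kernel on $\RR$ for which $\int V(\t)e^{\ii t\t}\d\t$ equals $1$ for $|t|\le n$, equals $0$ for $|t|\ge(1+\f\delta2)n$, and is linear in between. It satisfies
$$
|V(\t)|\le C\min\{|\t|^{-1},(\delta n\t^2)^{-1}\}.
$$
For $q\in\Pi_n$, the function $\t\mapsto q(u+\Gamma(\t))$ is a trigonometric polynomial of degree at most $n$, so $q(u)=\int V(\t)q(u+\Gamma(\t))\d\t$. With $\psi=\rho\,\overline{e_\xi}$, this gives
$$
 \int\psi q\,\d u=\int_\RR V(\t)\int\Big[\psi(u-\Gamma(\t))-e^{\ii n\lambda\t\,\xi\cdot y}\psi(u)\Big]q(u)\,\d u\,\d\t,
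$$
because the subtracted term has integral zero in $\t$.

We have $\|\Gamma(\t)\|\le C|\t|$, $\|\Gamma(\t)-\lambda\t y\|\le C\t^2$ and $n\le r^2$. Hence the unweighted $L^{p'}$ norm of the bracket, where $\f1p+\f1{p'}=1$, is at most
$$
 Cr^{d/p}\min\{1,r|\t|+n\t^2\}\le Cr^{d/p}(r|\t|)^{1/2}.
$$
For $p<\infty$, the weight is bounded below on the support of the bracket. Consequently,
$$
 \Big|\int\psi q\,\d u\Big|\le Cr^{d/p}\Big(\f r{\delta n}\Big)^{1/2}\|q\|_X\le Cr^{d/p}n^{-1/16}\|q\|_X .
$$
Now take $q=P(\varphi e_\xi)$ and use \eqref{eq:norms}.

(3) For a Schwartz function $f$, let
$$
Tf(v)=\int\rho(u)\,P\big[\varphi\,f(v-u+\cdot)\big](u)\,\d u .
$$
By Fourier inversion, $T$ is the multiplier operator with symbol $m_P(\xi/n)$. A change of variables and H\"older's inequality give
\begin{align*}
 \Big|\int(Tf)\,g\,\d v\Big|
 &=\Big|\iint\rho(u)\,g(v+u)\,P\big[\varphi f(v+\cdot)\big](u)\,\d u\,\d v\Big|\\
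 &\le C\|P\|\int\|\varphi f(v+\cdot)\|_{p,W}\,\|\rho\,g(v+\cdot)\|_{p'}\,\d v\\
 &\le C\|P\|\,\|\varphi\|_{p,W}\,\|\rho\|_{p'}\,\|f\|_p\,\|g\|_{p'} .
\end{align*}
Here $\|\varphi\|_{p,W}\|\rho\|_{p'}\le C$, and the multiplier norm is invariant under dilation.
\end{proof}

\begin{thm}\label{thm:div}
Let $\Omega$ be a convex body that is semialgebraic or strictly convex, and is not a centrally symmetric polytope. Let $W$ be a weight on $\Omega$, and let $1<p<\infty$, $p\ne2$. If $P_n$ is any projection of $L^p(\Omega,W)$ onto $\Pi_n$, then $\|P_n\|\to\infty$. In particular, $\sup_n\|S_n(W;f)\|_{p,W}=\infty$ for some $f\in L^p(\Omega,W)$.
\end{thm}

\begin{proof}
Choose $x$ in the open set of Theorem \ref{thm:geom} such that \eqref{eq:max} holds. Suppose that $\|P_n\|$ is bounded along a subsequence. By Lemma \ref{lem:dual}, every interior point of $B_x^*$ is interior to a set $E$ as in Proposition \ref{prop:transfer}. By parts (1) and (2) of that proposition, $m_{P_n}\to\one_{B_x^*}$ off $\partial B_x^*$ along the subsequence. By part (3), the multiplier norms stay bounded. So $\one_{B_x^*}$ is a multiplier of $L^p(\RR^d)$, contrary to Lemma \ref{lem:Fef}. The last assertion follows from the uniform boundedness principle.
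\end{proof}

The theorem applies, in particular, to all the weights $(t^2-\|x\|^2)^{\mu-\f12}t^\beta(1-t)^\gamma$ on the cone $\{(x,t):\|x\|\le t\le1\}$ considered in \cite{X20}. Together with Theorem \ref{thm:mean}, it gives the characterization stated in the introduction.

\begin{cor}\label{cor:main}
For a convex body $\Omega$ that is semialgebraic or strictly convex, the following are equivalent.
\begin{enumerate}
\item $\Omega$ is a centrally symmetric polytope.
\item There is $p\in(1,\infty)$, $p\ne2$, such that $S_n(1;f)\to f$ in $L^p(\Omega)$ for all $f\in L^p(\Omega)$.
\item There are a weight $W$ and $p\in(1,\infty)$, $p\ne2$, such that $L^p(\Omega,W)$ admits uniformly bounded projections onto the spaces $\Pi_n$.
\end{enumerate}
\end{cor}

\begin{rem}
Proposition \ref{prop:transfer} holds for every convex body. Hence mean convergence in $L^p$ always forces $\one_{B_x^*}$ to be an $L^p$ multiplier for a.e.\ $x$. We do not know whether this condition is sufficient for bodies with infinitely many facets. We have also not determined the largest interval of $p$ in Theorem \ref{thm:mean}.
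\end{rem}

\section{Projections in the uniform norm on polytopes}

Recall that $\Lambda_n(\Omega)$ is the infimum of the norms of the projections of $C(\Omega)$ onto $\Pi_n$. The lower bounds below follow the classical pattern of averaging a projection against suitable test functions. Inscribed ellipses take the place of the group of translations.

\begin{thm}\label{thm:Leb}
Let $\Omega$ be a convex polytope in $\RR^d$ with nonempty interior, and let $n\ge2$.
\begin{enumerate}
\item If $\Omega$ is centrally symmetric, then $c(\log n)^d\le\Lambda_n(\Omega)\le C(\log n)^d$. The upper bound holds for the projection $\sum_{I\in\CI}Q_n^I$.
\item If $\Omega$ is not centrally symmetric, then $\Lambda_n(\Omega)\ge c\sqrt n$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{The upper bound in (1).} By Theorem \ref{thm:formula}, $\sum_IQ_n^I$ is a projection. Write $\eta_j\cdot x=\cos\phi_j$ and use
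$$
\kappa_lT_l(\cos\phi)=e^{\ii l\phi}+e^{-\ii l\phi}-\delta_{l,0}.
$$
As a function of $\t$, the kernel $\sum_{|k|\le n}T_k^I(x)e^{-\ii k\cdot\t}$ becomes a signed sum of $3^d$ translates of kernels of the type \eqref{eq:Dirichlet}, each in at most $d$ variables. Hence $\|Q_n^I\|\le C(\log n)^d$.

\emph{The lower bound in (1).} We may assume that $n$ is large, that $\Omega$ is as in Section 3, and that its diameter is at most $1$. We apply Proposition \ref{prop:transfer} at $x=0$ to a projection $P$ of $C(\Omega)$.

We have $B_0=\Omega$. Indeed, $y\sin\t$ is an ellipse in $\Omega$ for $y\in\Omega$, and every ellipse satisfies $\g'(0)=\f12(\g(\f\pi2)-\g(-\f\pi2))$. Thus $B_0^*$ is the convex hull $E$ of the points $\pm\eta_j$, and these lie in the sets $E_\ell(0)$ of the partitions $\f12(1\pm\eta_j\cdot u)$.

Choose faces $F_0\subset\dots\subset F_d=E$ with $\dim F_j=j$, and points $v_j$ in their relative interiors, with $v_d=0$. For $t\in\RR^d$ let
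$$
 \xi(t)=\sum_{j=0}^{d-1}(t_j-t_{j+1})v_j,\qquad t_0=1 .
$$
Let $\beta=1/(20d)$ and
$$
 \Delta=\{t:\ n^{-2j\beta}\le|t_j|\le n^{-(2j-1)\beta},\ 1\le j\le d\}.
$$
On $\Delta$ we have $|t_{j+1}|\le n^{-\beta}|t_j|$ and $|t_j|\ge n^{-1/10}$. If all $t_j>0$, then $\xi(t)\in(1-t_d)E$. If some $t_j<0$, take a fixed $y_j\in\Omega$ with $F_{j-1}=\{\xi\in E:\xi\cdot y_j=1\}$. Then
$$
 1-\xi(t)\cdot y_j=t_j(1-v_j\cdot y_j)+O(n^{-\beta}|t_j|)\le-n^{-1/8}.
$$
By Proposition \ref{prop:transfer}, up to an error $O(n^{-1/16}\|P\|)$, the value $m_P(\xi(t))$ is $1$ in the first case and $0$ in the second. Therefore
$$
 \int_\Delta\f{m_P(\xi(t))}{t_1\cdots t_d}\,\d t=(\beta\log n)^d+O(\|P\|).
$$
On the other hand, the function $g(u)=\int_\Delta e^{\ii n\xi(t)\cdot u}(t_1\cdots t_d)^{-1}\d t$ is bounded uniformly in $u$ and $n$. Indeed, up to a factor of constant modulus, it is a product of $d$ integrals of $\sin(at)/t$ over intervals. The left-hand side above equals $\int\rho(u)P[\varphi\,g(\cdot-u)](u)\,\d u$, so it is $O(\|P\|)$. This proves that $\|P\|\ge c(\log n)^d$.

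\emph{Proof of (2).} Take $\ell$, $\CO$, $g$ and $J$ from Lemma \ref{lem:simplex}, and identify an orthonormal pair with $w=b+\ii a$. Let $w(\t)=e^{-\ii\t/2}w$. This is again an orthonormal pair, and its real part is $b(\t)$. The polynomials \eqref{eq:beam} satisfy $G_n^{w(\t)}=e^{-\ii n\t}G_n^w$ and
$$
 G_n^w(\g_{b,a}(\t))=\sum_\ve\Big(\tfrac12e^{\ii\t/2}\sum_j\ve_j|w_j|^2+\tfrac12e^{-\ii\t/2}\sum_j\ve_jw_j^2\Big)^{2n}.
$$
Since $\sum|w_j|^2=2$, the $n$-th Fourier coefficient of this function is
$$
\sum_\ve\Big(\tfrac12\sum_j\ve_j|w_j|^2\Big)^{2n}\ge2 .
$$
Let $P$ be a projection onto $\Pi_n$. Then $PG_n^w=G_n^w$, whereas the $(n+1)$-st Fourier coefficient of $(PG_{n+1}^w)\circ\g_{b,a}$ vanishes. Hence, for $w\in\CO$,
$$
 2\le\f1{2\pi}\int_0^{2\pi}P\big[G_n^{w(\t)}-G_{n+1}^{w(\t)}\big]\big(g(\t)+J(b(\t)^2)\big)\,\d\t .
$$

We integrate over $\CO$ with respect to the $O(k+1)$-invariant probability measure on orthonormal pairs. For fixed $\t$ this measure is preserved by $w\mapsto w(\t)$, so we can take $w(\t)$ as the new variable $b+\ii a$. The point of evaluation then depends only on $\t$ and $b$, and the integration in $a$ can be carried out inside $P$. It follows that
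\begin{equation}\label{eq:average}
 c\le\|P\|\,\sup_{b,s}\int|\zeta|^{2n}\,|1-\zeta^2|\,\d a,\qquad\zeta=(b+\ii a)\cdot s,
\end{equation}
where $b$ and $s$ are unit vectors in $\RR^{k+1}$, and $\d a$ is the uniform probability measure on the unit sphere of $b^\perp$.

Write $s=b\cos\phi+s'\sin\phi$ with a unit vector $s'\perp b$, and let $a\cdot s'=\cos\psi$. Then $\zeta=\cos\phi+\ii\sin\phi\cos\psi$, so that
$$
 |\zeta|^2=1-\sin^2\phi\,\sin^2\psi,\qquad|1-\zeta^2|\le4|\sin\phi| .
$$
The density of $\psi$ is a multiple of $\sin^{k-2}\psi$, which is bounded because $k\ge2$. The integral in \eqref{eq:average} is therefore at most
$$
 C|\sin\phi|\int_0^\pi e^{-n\sin^2\phi\,\sin^2\psi}\,\d\psi\le Cn^{-1/2}.
$$
This gives $\|P\|\ge c\sqrt n$ and completes the proof.
\end{proof}

\begin{rem}
Lagrange interpolation is a projection. Hence, on a polytope that is not centrally symmetric, every set of interpolation nodes for $\Pi_n$ has Lebesgue constant at least $c\sqrt n$. The exponent $\f12$ cannot be improved in general. On the triangle it is attained by the orthogonal projection for the weight $(x_1x_2(1-x_1-x_2))^{-1/2}$, which is a partial sum of the series in spherical harmonics on $\mathbb{S}^2$.
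\end{rem}

\end{document}
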